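\documentclass[a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}
\usepackage[capitalize]{cleveref}

\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\mix}{\operatorname{mix}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Densest $k$-Subgraph on Interval Graphs in Polynomial Time,\\ with an Application to Minimum Bisection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a graph and an integer $k$, Densest $k$-Subgraph asks for $k$ vertices that induce as many edges as possible. The question of its complexity on interval graphs goes back to Corneil and Perl (1984) and has been regarded as open even for unit interval graphs. Nonner gave a polynomial-time approximation scheme, which Alimi, M\"omke, Popa and Ruderer recently extended to a wider class of objectives. We prove that the problem can be solved exactly in deterministic polynomial time on all interval graphs. The algorithm allows vertex weights that are monotone under containment, and therefore also solves Minimum Bisection on unit interval graphs. It rests on a rigidity theorem for cuts in unit interval graphs: if no local exchange of vertices improves a cut by much, and the cut splits many consecutive cliques exactly in half, then one of these cliques is small. Consequently, a constant number of cardinalities determine the selected intervals through some point, up to an error that depends only on how far the solution is from being locally optimal. The algorithm stores one solution for each list of cardinalities and halves this error in every round.
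\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\I$ be a family of $n$ closed intervals on the real line. For $S\subseteq\I$, let $e(S)$ be the number of intersecting pairs in $S$, that is, the number of edges that $S$ induces in the interval graph of $\I$. In \emph{Densest $k$-Subgraph}, also called the $k$-cluster problem, the task is to maximize $e(S)$ subject to $|S|=k$.

The function $e$ is supermodular, so if vertices have a price instead of a budget, one minimum cut computation solves the problem. With a budget, the natural approach is a dynamic program along the line. Such a program has to know which intervals through the current point are selected, and there can be exponentially many candidates for this set, none of which dominates another.

Corneil and Perl~\cite{corneil-perl} proved the problem NP-hard on chordal graphs and left the case of interval graphs open. A polynomial algorithm was announced in a note by Mertzios~\cite{mertzios}, but the later literature~\cite{backer-keil,nonner,ampr} continues to treat the problem as unresolved, also for unit interval graphs; we use nothing from that note. Work since then has concentrated on approximation. Liazi, Milis and Zissimopoulos obtained the ratio $3$ on chordal graphs~\cite{lmz}, Backer and Keil the ratio $3/2$ on unit interval graphs~\cite{backer-keil}, and Nonner a polynomial-time approximation scheme (PTAS) on interval graphs~\cite{nonner}. Alimi, M\"omke, Popa and Ruderer~\cite{ampr} showed that the pieces of Nonner's decomposition can be solved exactly, and derived a PTAS for a class of coverage objectives that includes $e$. They also proved that another member of this class, Maximum Interval Multicover, is NP-hard on unit intervals. An exact polynomial algorithm therefore has to use a special property of $e$.

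We identify such a property and obtain an exact polynomial algorithm from it.

\subsection{Our results}\label{sec:results}

Weights $w:\I\to\mathbb{Q}$ are \emph{monotone} if $w(J)\ge w(J')$ whenever $J\supseteq J'$. They may be negative and are encoded in binary. Let
\[
f(S)=e(S)+\sum_{J\in S}w(J).
\]

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm that, given $\I$, monotone weights and an integer $0\le k\le n$, finds a set $S\subseteq\I$ of size $k$ that maximizes $f(S)$. In particular, Densest $k$-Subgraph on interval graphs is solvable in polynomial time.
\end{theorem}

An interval representation can be computed from the graph~\cite{booth-lueker}, so it need not be part of the input. The exponent of the running time is an absolute constant. It is very large, and we have made no attempt to reduce it.

The weights give two further results. Following~\cite{ampr}, for rationals $0=\lambda_0\le\lambda_1\le\lambda_2$ the \emph{edge utility} of a vertex set $S$ is the sum of $\lambda_{|\{u,v\}\cap S|}$ over all edges $\{u,v\}$.

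\begin{theorem}\label{thm:apps}
The following problems are solvable in polynomial time.
\begin{enumerate}[(a)]
\item On unit interval graphs, choosing $k$ vertices with the fewest edges to the other vertices. This includes Minimum Bisection.
\item On interval graphs, choosing at most $k$ vertices of maximum edge utility, if $\lambda_2\ge2\lambda_1$.
\end{enumerate}
\end{theorem}

We are not aware of an earlier polynomial algorithm for part~(a). For part~(b), a PTAS was given in~\cite{ampr}.

\subsection{Technical overview}\label{sec:overview}

\paragraph*{Sections and signatures.}
As in~\cite{nonner,ampr}, an optimal solution $T$ comes with a sequence of points, which we call a frame. Intervals that contain two of these points are selected, intervals that contain none are not, and the others form one clique for each point. A \emph{section} is the set of selected intervals through a point. If two sections a bounded number of frame points apart are known, the part between them can be optimized exactly. It therefore suffices to find a polynomial pool of sections that contains a suitable one every few frame points. We index this pool by \emph{signatures}. A signature lists a constant number of consecutive frame points and the number of selected intervals in each of their cliques.

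\paragraph*{Two solutions define a cut.}
Let $S$ be another solution, and colour $T\setminus S$ positive and $S\setminus T$ negative. Redistributing these intervals between the two solutions changes $f(S)+f(T)$ by the decrease in the number of edges between the colours. If $S$ cannot be improved much locally, the colouring is thus locally a nearly minimum cut with prescribed side sizes. If $S$ and $T$ share a signature, this cut splits several consecutive cliques in half. After an uncrossing step, we may assume that the graph is a unit interval graph.

\paragraph*{Rigidity.}
Suppose that these cliques are all large. We compare the cut with the one obtained by sorting the colours on a stretch of the line. The comparison shows that the number of vertices grows exponentially in one direction, with the two colours interleaved. The main difficulty is to show that this growth cannot stop. Sorting may have to split a clique to keep the sizes of the sides, and we bound the net loss by about $E^2/4$, where $E$ is the size of a nearby monochromatic clique. A second inequality shows that such a clique can only occur behind about $E^2/3$ cut edges, all of which are removed by sorting. Since $1/3>1/4$, sorting wins wherever the interleaving ends. So the growth continues forever, which is impossible in a finite graph (\Cref{thm:rigid}).

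\paragraph*{Refining the pool.}
Suppose that the pool contains sections that can be substituted into $T$ at a loss of at most $\eta$ each. A dynamic program describes all solutions assembled from the pool that no local change improves by more than $3\eta$. For every signature we keep one such solution, chosen arbitrarily. By rigidity, the solutions kept for the signatures of $T$ have sections with loss at most $\eta/2$. The size of the new pool does not depend on that of the old one, so we can repeat this step until the loss vanishes.

\subsection{Related work}\label{sec:related}

On general graphs, Densest $k$-Subgraph has an $O(n^{1/4+\varepsilon})$-approximation~\cite{bccfv}, and the Exponential Time Hypothesis excludes ratios below an almost polynomial bound~\cite{manurangsi}. Minimum Bisection is NP-hard on unit disk graphs~\cite{diaz-mertzios} and on co-comparability graphs~\cite{hks}, both of which contain the unit interval graphs.

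Two of our ideas have precedents in other areas. Mramor and Rink~\cite{mramor-rink} showed, by exchanging parts of two minimizers, that minimizers of monotone recurrence relations are either well ordered or grow exponentially. Our growth estimate is of this kind; what is specific to our setting is the pair of inequalities that prevents the growth from ending. Maintaining a polynomial set of partial solutions, which is repeatedly trimmed and made more accurate, is the strategy of Landau, Vazirani and Vidick~\cite{lvv} for one-dimensional quantum systems.

\Cref{sec:prelim,sec:window} adapt known tools from~\cite{nonner,ampr}. \Cref{sec:rigid} proves the rigidity theorem and can be read independently of them. \Cref{sec:algo} proves \Cref{thm:main}, and \Cref{sec:apps} proves \Cref{thm:apps}.

\section{Preliminaries and frames}\label{sec:prelim}

\paragraph*{Conventions.}
The endpoints of an interval $J$ are $\ell(J)$ and $r(J)$. We separate equal endpoints, placing left endpoints before right endpoints. This preserves all intersections and creates no new containment, so we assume that all endpoints are distinct. The formula for $f$ applies to every finite family of weighted intervals. A set $U\subseteq\J\subseteq\I$ is \emph{closed in $\J$} if every member of $\J$ that contains a member of $U$ belongs to $U$. It is \emph{closed} if it is closed in $\I$. A set of points \emph{pierces} $U$ if every member of $U$ contains one of them.

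\begin{lemma}[containment exchange~\cite{nonner}]\label{lem:exchange}
Let $U\subseteq\J\subseteq\I$. By repeatedly replacing a member of $U$ with an interval of $\J\setminus U$ that contains it, one reaches a set that is closed in $\J$. No step decreases $f(U\cup Z)$, for any $Z\subseteq\I\setminus\J$.
\end{lemma}

\begin{proof}
The new interval has at least the weight of the old one and meets every interval that the old one meets. The total length increases in every step, so the process ends.
\end{proof}

\paragraph*{Sites and frames.}
Let $R$ be the absolute constant of \Cref{thm:rigid}, and put
\[
B=12(4R+2).
\]
We fix $O(n)$ points called \emph{sites}: one in each gap between consecutive endpoints, $4B+1$ to the left of all intervals, and one to their right. For a site $x$, let $\I_x$ be the set of intervals that contain $x$.

\begin{definition}[frame]
A \emph{frame} of $S\subseteq\I$ is a sequence of sites $x_0<\dots<x_m$, from the first site to the last, such that every interval of $S$ contains at least one of them and every interval that contains at least two of them belongs to $S$. Its \emph{slabs} are the intervals $[x_j,x_{j+1}]$, and its \emph{families} are
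\[
M_j=\{J\in\I:\ x_{j-1}<\ell(J)<x_j<r(J)<x_{j+1}\}\qquad(0<j<m).
\]
\end{definition}

Each family is a clique, and there is no edge between $M_j$ and $M_{j'}$ if $|j-j'|\ge2$.

\begin{lemma}[greedy sites~\cite{nonner,ampr}]\label{lem:greedy}
Let $U$ be closed in $\J$. There are $h\ge0$ sites that pierce $U$ such that every member of $\J$ containing two of them belongs to $U$, and $U$ has $h$ pairwise disjoint members.
\end{lemma}

\begin{proof}
Let $I_1$ be the member of $U$ that ends first, and let $I_{j+1}$ be the member that ends first among those starting after $r(I_j)$, as long as there is one. Let $x_j$ be the site immediately to the left of $r(I_j)$. For $J\in U$, take the last $j$ with $r(I_j)\le r(J)$. The greedy rule gives $\ell(J)<r(I_j)$, so $x_j\in J$. An interval that contains $x_j$ and $x_{j+1}$ contains $I_{j+1}$.
\end{proof}

For the rest of the paper we fix a closed optimal solution $T$ and a frame $x_0<\dots<x_m$ of $T$. They exist by \Cref{lem:exchange,lem:greedy}. By adding sites to the left of all intervals, we make $m$ a multiple of $2B$ with $m\ge4B$. The algorithm knows neither $T$ nor its frame.

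\section{Optimizing between two sections}\label{sec:window}

A \emph{section} is a pair $(y,Y)$ of a site $y$ and a closed set $Y\subseteq\I_y$. An interval is \emph{inside} $(y,y')$ if it is contained in this open interval. Such an interval meets only intervals inside $(y,y')$ and members of $\I_y\cup\I_{y'}$. Hence, if $S\cap\I_y=Y$ and $S\cap\I_{y'}=Y'$, then replacing the part $U$ of $S$ inside $(y,y')$ by another set $U'$ inside $(y,y')$ changes $f(S)$ by
\begin{equation}\label{eq:local}
f(Y\cup U'\cup Y')-f(Y\cup U\cup Y').
\end{equation}

\begin{definition}[window]
A \emph{window} of length $h$ consists of sites $y_0<\dots<y_h$, sections $(y_0,Y)$ and $(y_h,Y')$, and integers $0\le a_j\le|M_j|$ for $0<j<h$. Here the families $M_j$ are formed from these sites as for a frame. A \emph{choice} is a set $U$ of intervals inside $(y_0,y_h)$ that consists of all such intervals containing at least two of the sites and exactly $a_j$ members of each $M_j$. Its \emph{value} is $f(Y\cup U\cup Y')$.
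\end{definition}

The next lemma is the exact window algorithm of Alimi et al.~\cite{ampr} in our notation. We include a proof because our windows and objective differ slightly from theirs.

\begin{lemma}[windows]\label{lem:window}
For every fixed $h$, a choice $U$ of maximum value in which each $U\cap M_j$ is closed in $M_j$ can be computed in polynomial time.
\end{lemma}

\begin{proof}
Let $F$ consist of $Y$, $Y'$ and the intervals inside $(y_0,y_h)$ that contain two of the sites. Up to a constant, the value of a choice is the sum, over all $j$ and all selected $J\in M_j$, of three terms: $w(J)$, the number of members of $F$ that meet $J$, and the number of selected members of $M_{j+1}$ that start before $r(J)$.

For $0\le j<h$, let $L_j$ list the endpoints of family members in $(y_j,y_{j+1})$ in increasing order. A dynamic program processes one endpoint at a time, always the next one of some list. It stores its position in each list. A member counts as selected if its left endpoint is processed before its right endpoint; at either endpoint, this can be read from the positions. The program also stores, for each $j$, the number of processed left endpoints of selected members of $M_j$, and requires that this counter ends at $a_j$. At the right endpoint of a selected $J\in M_j$ it collects the three terms, the last of which is the current counter of $M_{j+1}$ (or zero if $j=h-1$). There are $n^{O(h)}$ states, and every complete run yields a choice and its correct value.

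Conversely, consider a choice that is closed in every family. Call the next endpoint of a list \emph{blocked} if it is the left endpoint of an unselected member whose right endpoint is unprocessed, or the right endpoint of a selected member whose left endpoint is unprocessed. A run that never processes a blocked endpoint yields the given choice. Suppose that some lists are unfinished and all of them are blocked. The first unfinished list is blocked at a left endpoint. Let $L_{j-1}$ be the last list blocked at a left endpoint, say that of the unselected $J\in M_j$. Then $L_j$ is unfinished, so it is blocked at the right endpoint of a selected $J'\in M_j$. Thus $\ell(J)<\ell(J')$ and $r(J')<r(J)$, which contradicts closedness.

By \Cref{lem:exchange}, the program therefore finds a choice of maximum value, and this choice can be made closed in every family.
\end{proof}

\begin{lemma}[best replacement]\label{lem:replace}
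Fix $p$. Given sections $(y,Y)$ and $(y',Y')$ and an integer $a$, one can compute in polynomial time the maximum of $f(Y\cup U\cup Y')$ over all sets $U$ of $a$ intervals inside $(y,y')$ that can be pierced by $p$ points.
\end{lemma}

\begin{proof}
The exchanges of \Cref{lem:exchange} preserve a piercing set, so some maximizer is closed among the intervals inside $(y,y')$. By \Cref{lem:greedy}, it is a choice of a window of length at most $p+1$ between the two sections. Conversely, every choice of such a window is pierced by $p$ points. We enumerate the windows of this kind whose choices have size $a$ and apply \Cref{lem:window}.
\end{proof}

\section{Rigidity of nearly minimum cuts}\label{sec:rigid}

In this section, $V$ is a finite set of real numbers, called vertices. Two distinct vertices are adjacent if their distance is at most $1$. A \emph{colouring} is a map $s:V\to\{+1,-1\}$. An edge is \emph{mixed} if its ends have different colours, and $\cut(s)$ is the number of mixed edges. For $X\subseteq\mathbb{R}$, let $\mu^+(X)$ and $\mu^-(X)$ be the numbers of positive and negative vertices in $X$, let $\mu(X)$ be their sum, and let $\mix(X)$ be the number of mixed edges with at least one end in $X$. A \emph{recolouring in $X$} changes colours only in $X$ and preserves the number of vertices of each colour. Its \emph{gain} is the decrease of the cut.

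\begin{theorem}[rigidity]\label{thm:rigid}
There is an absolute integer constant $R$ with the following property. Let $s$ be a colouring, and let $\gamma>0$, $\alpha\le-2R$ and $\omega\ge2R$. Suppose that
\begin{enumerate}[(a)]
\item each of $[\alpha-1,\alpha)$ and $(\omega,\omega+1]$ contains vertices of at most one colour;
\item no recolouring in a subinterval of $[\alpha,\omega]$ of length at most $4R$ has gain more than $\gamma$;
\item no integer in $[-2R,2R]$ is a vertex, and $\mu^+((j,j+1))=\mu^-((j,j+1))$ for all integers $-2R\le j<2R$.
\end{enumerate}
Then $\mu([j,j+3])\le\sqrt\gamma/4$ for some integer $j$ with $-2R\le j\le2R-3$.
\end{theorem}

All constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ in this section are absolute. In particular, they do not depend on $R$, which is chosen last, as a sufficiently large multiple of $20$.

\subsection{Large cliques need mixed edges}\label{sec:chains}

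The \emph{field} at a real number $z$ is
\[
\varphi(z)=\mu^+([z-1,z+1])-\mu^-([z-1,z+1]).
\]
Changing the colour of a single vertex $v$ changes the cut by $s(v)\varphi(v)-1$.

\begin{definition}[chain]
Let $\delta\ge0$ and $c\in\{+1,-1\}$. A \emph{chain} of colour $c$ and tolerance $\delta$ is a finite increasing sequence of real numbers, with consecutive differences at most $1$, all of which satisfy $c\,\varphi(z)\ge-\delta$. It \emph{spans} $[b,a]$ if its first point is at most $b$ and its last point is at least $a$. An interval is \emph{$\delta$-crossed} if it is spanned by chains of both colours with tolerance $\delta$.
\end{definition}

The points of a chain need not be vertices. An inclusion-minimal chain spanning $[0,a]$ has at most two points in every interval of length $1$, and so it has $O(a)$ points if $a\ge1$.

\begin{lemma}[cliques]\label{lem:clique}
Let $a\ge1$, let $[0,a]$ be $\delta$-crossed, and let $\mu([-2,1])\le\sigma$. Then every nonempty monochromatic clique $Z\subseteq[-2,a]$ satisfies
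\[
|Z|\le\sqrt{3\mix([0,\max Z])}+\sigma+O(a\delta).
\]
\end{lemma}

\begin{proof}
Fix minimal spanning chains of both colours. Let $\nu(y)$ be the number of their points that are less than $y$ plus the number of their points that are at most $y$. Then $\nu(y)=O(a)$. We prove the bound with $\nu(\max Z)\,\delta$ as its last term, by induction on $\nu(\max Z)$.

If $\min Z<0$, then $Z\subseteq[-2,1]$ and $|Z|\le\sigma$. Otherwise, say that $Z$ is negative, and take consecutive points $u<u'$ of the positive chain with $u\le\min Z\le u'$. Then $u\ge-1$, $\nu(\max Z)\ge1$ and $Z\subseteq[u,u'+1]\subseteq[u'-1,u'+1]$. We may assume $|Z|>\delta$. Put
\[
z=|Z|-\delta,\qquad p=\max\{|Z\cap[u,u']|-\delta,\,0\},\qquad q=z-p,
\]
so that $0\le q\le|Z\cap(u',u'+1]|$, and
\[
A=\mu^+((u',u'+1]),\quad D=\mu^+([u'-1,u']),\quad D'=\mu^+([u'-1,u+1]),\quad C=\mu^+([u-1,u'-1)).
\]
We have $D'\ge D$. The chain conditions at $u'$ and $u$ give $A+D\ge z$ and $D'+C\ge p$. We claim that
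\begin{equation}\label{eq:options}
3(Aq+D'p)+C^2\ge z^2\qquad\text{or}\qquad q>0\ \text{ and }\ 3Aq+D^2\ge z^2 .
\end{equation}
If $q\le p$, let $t=\max\{p-C,0\}$. Then $Aq+D'p=(A+D')q+D'(p-q)\ge zq+t(p-q)$ and $C\ge p-t\ge0$. The first alternative follows from
\[
3zq+3t(p-q)+(p-t)^2-z^2=pq+2q^2+t(p-3q)+t^2\ge3q^2-2qt+t^2\ge0 .
\]
If $z/3\le p<q$, then $Aq+D'p\ge(A+D)p\ge z^2/3$, and the first alternative holds again. If $p<z/3$, then $3q>2z$, and $3Aq+D^2\ge2z(z-D)+D^2\ge z^2$. This proves~\eqref{eq:options}.

The vertices counted by $A$ are adjacent to all of $Z\cap(u',u'+1]$, and those counted by $D'$ are adjacent to all of $Z\cap[u,u']$. In the first alternative, let $Z'$ be the clique counted by $C$ and let $g=Aq+D'p$. The edges just described have both ends in $[u'-1,\infty)$, and $Z'$ lies to the left of $u'-1\le u\le\max Z$. In the second alternative, let $Z'$ be the clique counted by $D$ and let $g=Aq$. The edges of the first kind have both ends in $(u',\infty)$, and $Z'\subseteq(-\infty,u']$, where $u'<\max Z$.

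In both cases, at least $g$ mixed edges have an end in $Z$ and lie strictly to the right of $Z'$, and
\[
|Z|\le\delta+\sqrt{3g+|Z'|^2}.
\]
If $Z'$ is empty, we are done. Otherwise $Z'\subseteq[-2,a]$ and $\nu(\max Z')<\nu(\max Z)$, and $g'=\mix([0,\max Z'])$ satisfies $g+g'\le\mix([0,\max Z])$. With $\tau=\sigma+\nu(\max Z')\delta$, induction and the triangle inequality give
\[
|Z|\le\delta+\sqrt{3g+\bigl(\sqrt{3g'}+\tau\bigr)^2}\le\sqrt{3(g+g')}+\tau+\delta.\qedhere
\]
\end{proof}

\subsection{Sorting the colours}\label{sec:sort}

An edge \emph{crosses} $x$ if one of its ends is at most $x$ and the other is greater than $x$. Let $\kappa(a)$ be the number of edges with two positive ends that cross $a$, plus the number of mixed edges whose positive end lies in $(a,a+3]$. The next lemma shows that, apart from one short exceptional stretch, a crossed interval is controlled by its two ends.

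\begin{lemma}[sorting]\label{lem:sort}
Let $a\ge1$, let $[0,a]$ be $\delta$-crossed, and let $\mu([-2,1])\le\sigma$. Suppose that no recolouring in $(0,a]$ has gain more than $\gamma$, and put $\Theta=\kappa(a)+\gamma+\sigma^2+a^2\delta^2$. Then there is a real number $x$ such that
\begin{enumerate}[(i)]
\item $\mix\bigl([0,a]\setminus[x-1,x+2]\bigr)=O(\Theta)$;
\item $\mu\bigl([0,a-2]\setminus[x-1,x+3]\bigr)=O(a\sqrt\Theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $x\in[0,a]$ with $\mu((0,x])=\mu^+((0,a])$. We consider the recolouring that makes $(0,x]$ positive and $(x,a]$ negative. All counts below refer to the original colouring.

\emph{The gain.} Let $X$ be the number of monochromatic edges that cross $x$. Let $G$ be the number of mixed edges that have an end in $[-1,a+2]$ and do not cross $x$. An edge counted by $G$ becomes monochromatic unless it lies in $[-2,1]$ or its positive end lies in $(a,a+3]$. An edge that becomes mixed lies in $[-2,1]$, or crosses $x$, or has two positive ends and crosses $a$. Therefore
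\begin{equation}\label{eq:gain}
\gamma\ge G-X-\kappa(a)-\sigma^2 .
\end{equation}
We have $G\ge G_0+G_1+G_2$, where $G_1=\mix([0,x-1))$, $G_2=\mix((x+2,a])$, and $G_0$ counts the mixed edges that lie in $[x-1,x]$ or in $(x,x+2]$.

\emph{The loss at $x$.} Let $P_L,N_L$ be the numbers of positive and negative vertices in $[x-1,x]$, and let $P_R,N_R$ be those in $(x,x+1]$. Put $d=P_R-N_L$. The bounds $X\le P_LP_R+N_LN_R$ and $G_0\ge P_LN_L+P_RN_R$ give
\begin{equation}\label{eq:basic}
X-G_0\le(P_L-N_R)(P_R-N_L)=d\,(\varphi(x)-d).
\end{equation}
We improve this estimate when $|\varphi(x)|$ is large. Assume $\varphi(x)\ge0$; otherwise the argument is the same with the colours exchanged. Take consecutive points $v<v'$ of the negative chain with $v\le x\le v'$, and put
\[
E=\mu^-([v-1,x-1)),\quad Q=\mu^+((v+1,x+1]),\quad E'=\mu^-((x+1,v'+1]),\quad Q'=\mu^+([x-1,v'-1)).
\]
The chain conditions give $\delta\ge\varphi(v)\ge\varphi(x)-Q-E$ and $\delta\ge\varphi(v')\ge\varphi(x)-Q'-E'$. The vertices counted by $Q$ lie in $(v',x+1]$. They are not adjacent to those counted by $Q'$, and they are adjacent to all those counted by $E'$. So the bound on $X$ improves by $QQ'$, the bound on $G_0$ improves by $QE'$, and we may subtract $Q(Q'+E')$ from the right-hand side of~\eqref{eq:basic}.

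Let $F=E+3\delta$ and $t=\max\{|\varphi(x)|-F,0\}$. If $t>0$, then $Q\ge t$ and $Q'+E'\ge F+t-\delta\ge\frac23F+t$. Using $|d|(F+t)\le\frac78d^2+\frac27(F+t)^2$, we obtain in all cases
\begin{equation}\label{eq:loss}
X-G_0\le|d|(F+t)-d^2-t\bigl(\tfrac23F+t\bigr)\le\tfrac27F^2-\tfrac18d^2 .
\end{equation}

\emph{Paying for the loss.} The vertices counted by $E$ form a monochromatic clique in $[-2,x-1)$. By \Cref{lem:clique}, $F\le\sqrt{3G_1}+\sigma+O(a\delta)$. Since $(y+y')^2\le\frac{13}{12}y^2+13y'^2$ for all reals $y,y'$, this yields $\frac27F^2\le\frac{13}{14}G_1+O(\sigma^2+a^2\delta^2)$. With~\eqref{eq:gain} and~\eqref{eq:loss} we get
\[
\tfrac1{14}G_1+G_2+\tfrac18d^2=O(\Theta),
\]
which proves~(i).

\emph{The number of vertices.} By \Cref{lem:clique}, every monochromatic clique in $[0,x-1)$ now has $O(\sqrt\Theta)$ vertices. Hence $\mu([0,x-1))=O(a\sqrt\Theta)$, and (ii) holds if $x>a-1$. Otherwise, the choice of $x$ gives $\mu^+((x,a])=\mu^-((0,x])$, so
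\[
\mu^+((x+1,a])\le\mu^-([0,x-1))+N_L-P_R\le\mu([0,x-1))+|d|=O(a\sqrt\Theta).
\]
Every negative vertex in $(x+3,a-2]$ is within distance $1$ of a point $u\in(x+2,a-1]$ of a minimal positive chain spanning $[0,a]$. For these points, $[u-1,u+1]\subseteq(x+1,a]$ and $\mu^-([u-1,u+1])\le\mu^+([u-1,u+1])+\delta$. Summing over them counts every positive vertex $O(1)$ times. Thus $\mu^-((x+3,a-2])=O(a\sqrt\Theta)$.
\end{proof}

\subsection{Growth cannot stop}\label{sec:growth}

\Cref{lem:sort}(i) leads to exponential growth through the following observation.

\begin{lemma}[doubling]\label{lem:double}
Let $K\ge1$ and $z_1,\dots,z_N\ge z>0$. Suppose that for every $t$, the sum of $z_1,\dots,z_{t-1}$ is at most $Kz_t$ after at most two of its terms are omitted. Then $z_t\ge2^{\lfloor(t-1)/L\rfloor}z$, where $L=\lceil2K\rceil+2$.
\end{lemma}

\begin{proof}
If $L$ terms are at least $y$, then all terms after them are at least $2y$.
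\end{proof}

A seed records that growth towards the right has begun.

\begin{definition}[seed]
In the setting of \Cref{thm:rigid}, a \emph{seed} is a pair $(b,\sigma)$ with $\sigma\ge\sqrt\gamma$ and $[b-15,b+R]\subseteq[\alpha,\omega]$ such that
\begin{enumerate}[({S}1)]
\item $\mu([b-16,b+1])\le\sigma$, and $[b-15,b)$ contains more than $\gamma/\sigma$ vertices of each colour;
\item $[b,b+R]$ is $\sigma$-crossed;
\item $[b,b+R-3]$ contains two intervals at distance more than $4$, each with at least $R^3\sigma$ vertices.
\end{enumerate}
\end{definition}

\begin{lemma}[no seeds]\label{lem:seed}
If $R$ is sufficiently large and conditions (a) and (b) of \Cref{thm:rigid} hold, then there is no seed.
\end{lemma}

\begin{proof}
From a seed $(b,\sigma)$ we construct a seed $(b',\sigma')$ for the same colouring with $b'\ge b+R$. As all seeds satisfy $b\le\omega$, this proves the lemma. Translate the line so that $b=0$, and put $\omega'=\min\{3R,\omega\}\ge R$ and $\delta=5\sigma$.

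\emph{Step 1: making vertices agree with their fields.} As long as some vertex $v\in[0,\omega']$ has $s(v)\varphi(v)<-2\sigma$ in the current colouring, exchange its colour with that of an oppositely coloured vertex in $[-15,0)$. The change at $v$ decreases the cut by more than $2\sigma$, and the other vertex has degree less than $\sigma$. So each exchange has gain more than $\sigma$. By~(b), the number of exchanges stays below $\gamma/\sigma\le\sigma$. By~(S1), a partner is therefore always available.

The final colouring $\bar s$ differs from $s$ in at most $2\sigma$ vertices, so the two fields differ by at most $4\sigma$. Hence $[0,R]$ is $\delta$-crossed under $\bar s$, and every vertex in $[0,\omega']$ satisfies the chain condition for its own colour with tolerance $\delta$. Since $\cut(\bar s)\le\cut(s)$, no recolouring of $\bar s$ in $[0,\omega']$ has gain more than $\gamma\le\sigma^2$. Steps 2 and 3 refer to $\bar s$.

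\emph{Step 2: both chains continue.} For each colour, take a chain spanning $[0,R]$ and delete its points beyond $R$. Then, as long as possible, append a vertex of that colour from $(z,z+1]\cap[0,\omega']$, where $z$ is the current last point. Both chains end in $(R-1,\omega']$. Call a chain with last point $z$ \emph{dead} if $(z,z+1]$ contains no vertex of its colour.

Suppose that there is a dead chain. Take one whose last point $a$ is smallest, and say that it is positive. If the negative chain ends before $a$, it is not dead, and we append a negative vertex within distance $1$ of its end; this vertex lies beyond $\omega'\ge a$. In either case, cut the negative sequence off at its first point $v\ge a$. All its points that are at most $a$ satisfy the chain condition. Now form an auxiliary graph by deleting all vertices beyond $a+1$ and, if $v>a$, inserting enough negative vertices in $(a+1,v+1]$ to make $\varphi(v)\le0$. This changes neither the field on $(-\infty,a]$ nor the gain of any recolouring in $(0,a]$. In the auxiliary graph, $[0,a]$ is $\delta$-crossed and there is no positive vertex beyond $a$, so $\kappa(a)=0$. \Cref{lem:sort} applies with $\Theta=O(R^2\sigma^2)$. One of the two intervals of~(S3) avoids $[x-1,x+3]$, and so it has $O(R^2\sigma)$ vertices. For large $R$, this is a contradiction.

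Thus no chain is dead. Both chains then end beyond $\omega'-1$, and $(\omega',\omega'+1]$ contains vertices of both colours. Step~1 changed no colour beyond $\omega$, so (a) implies $\omega'=3R<\omega$. In particular, $[0,3R-1]$ is $\delta$-crossed.

\emph{Step 3: the mixed edges multiply.} Let $\rho=R/10$. For integers $\rho\le t\le2\rho$, let $q_t$ be the number of mixed edges with both ends in the cell $C_t=[10t,10t+10)$. Choose a point $a\in[10t+3,10t+4]$ of the negative chain. Define $P_L,N_L,P_R,N_R$ at $a$ as in the proof of \Cref{lem:sort}, and let $p=\min\{P_L,P_R\}$. Since $\varphi(a)\le\delta$, the number of edges with two positive ends that cross $a$ is at most
\[
P_LP_R=p(P_L+P_R)-p^2\le p(N_L+N_R)+p\delta-p^2\le P_LN_L+P_RN_R+\delta^2\le q_t+\delta^2 .
\]
Hence $\kappa(a)\le2q_t+\delta^2$, and \Cref{lem:sort} applies to $[0,a]$ with $\Theta=O(q_t+R^2\sigma^2)$. Part~(ii) of that lemma and (S3) give $R^6\sigma^2=O(R^2q_t+R^4\sigma^2)$. For large $R$, we conclude that
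\begin{equation}\label{eq:qlarge}
q_t\ge R^3\sigma^2\qquad(\rho\le t\le2\rho),
\end{equation}
and so $\Theta=O(q_t)$. The two parts of \Cref{lem:sort} now read as follows.
\begin{enumerate}[(A)]
\item After at most two terms are omitted, the sum of $q_\rho,\dots,q_{t-1}$ is $O(q_t)$.
\item Of any two subintervals of $[0,10t]$ at distance more than $4$, one has $O(R\sqrt{q_t})$ vertices.
\end{enumerate}

\emph{Step 4: the next seed.} Choose $b'\in\{R+13,R+43\}$ so that $\sigma'=\mu([b'-16,b'+1])$ is smallest. Note that $[b'-15,b'+R]\subseteq[0,3R-1]\subseteq[\alpha,\omega]$. By~(B), $q_t=\Omega(\sigma'^2/R^2)$ for all $t\ge\rho+5$. By~(A) and \Cref{lem:double}, both $q_{2\rho-3}$ and $q_{2\rho-1}$ are at least $2^{\Omega(R)}\sigma'^2/R^2\ge R^6\sigma'^2$. The corresponding cells thus have at least $R^3\sigma'$ vertices each, which is (S3) for $(b',\sigma')$.

By~\eqref{eq:qlarge}, the cell $[b'-13,b'-3)$ has at least $R^{3/2}\sigma$ vertices of one colour under $\bar s$. The cell is covered by the intervals $[z-1,z+1]$ of $O(1)$ points $z$ of the chain of the other colour. So there are $\Omega(R^{3/2}\sigma)-\delta$ vertices of the other colour within distance $2$ of the cell. As $s$ and $\bar s$ differ in at most $2\sigma$ vertices, $[b'-15,b')$ has more than $9\sigma$ vertices of each colour under $s$, if $R$ is large. Thus $\sigma'\ge9\sigma\ge\sqrt\gamma$ and $\gamma/\sigma'\le\sigma$, and (S1) holds. Finally, $[b',b'+R]$ is $\delta$-crossed under $\bar s$. It is therefore $9\sigma$-crossed under $s$, which gives~(S2).
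\end{proof}

\begin{proof}[Proof of \Cref{thm:rigid}]
We assume that the conclusion fails and find a seed. By~(c), the field vanishes at all integers of $[-2R+1,2R-1]$, so this interval is $0$-crossed. For integers $|t|\le R/20$, let $D_t=[20t-10,20t+10]$. For $1\le t\le R/20$, let
\[
u_t=\mu(D_t)^2+\mu(D_{-t})^2>\gamma/16 .
\]
The vertices of $D_t$ form twenty cliques, each of which is split in half. By the Cauchy--Schwarz inequality, $D_t$ contains at least $\mu(D_t)^2/80$ mixed edges.

Apply \Cref{lem:sort} to $[-20t,20t]$, after a translation, with $\delta=0$ and $\sigma=\mu(D_{-t})$. Since $\kappa(20t)\le\mu(D_t)^2$, we have $\Theta\le u_t+\gamma=O(u_t)$. So the sum of $u_1,\dots,u_{t-1}$ is $O(u_t)$ after at most two terms are omitted. Choose $j\in\{1,2,3\}$ with $u_j$ smallest. Then $u_t=\Omega(u_j)$ for all $t$, and \Cref{lem:double} gives $u_t\ge2^{\Omega(R)}u_j$ for the three indices $t=R/20-1$, $R/20-3$ and $R/20-5$. The hypotheses are invariant under reflection of the line, so we may assume that $\mu(D_t)^2\ge u_t/2$ for two of these indices.

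Let $b=20j+8$ and $\sigma=32\sqrt{u_j}>8\sqrt\gamma$. Then $[b-16,b+1]\subseteq D_j$, and $[b-15,b)$ has more than $\sqrt\gamma/8>\gamma/\sigma$ vertices of each colour. This is~(S1). Condition (S2) holds because $b+R\le2R-1$, and the two large cells give (S3) for large $R$. So $(b,\sigma)$ is a seed, contrary to \Cref{lem:seed}.
\end{proof}

\section{From rigidity to an exact algorithm}\label{sec:algo}

We first describe the algorithm. We then transfer \Cref{thm:rigid} to pairs of solutions and use it to show that every round improves the pool.

\subsection{The algorithm}\label{sec:rounds}

A \emph{pool} is a set of sections that includes the empty sections at the first and the last site. A \emph{block} is a window of length $h$ with $B\le h\le3B$ whose sections $(y_0,Y)$ and $(y_h,Y')$ belong to the pool and satisfy
\[
\I_{y_0}\cap\I_{y_1}\subseteq Y\qquad\text{and}\qquad\I_{y_{h-1}}\cap\I_{y_h}\subseteq Y'.
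\]
Its \emph{filling} is the choice computed by \Cref{lem:window}. Two blocks are \emph{consecutive} if the second starts with the section with which the first ends. A \emph{path} is a sequence of at least two blocks, each consecutive to the previous one, that leads from the first site to the last. Its \emph{output} is the union of the interval sets of its sections and its fillings.

\begin{lemma}[outputs]\label{lem:output}
The output $S$ of a path is closed, and the sites of the blocks form a frame of $S$. For every section $(y,Y)$ of the path, $S\cap\I_y=Y$. The part of $S$ inside a block is the filling of that block.
\end{lemma}

\begin{proof}
Every member of $S$ contains a site of the path. Consider an interval that contains two such sites. If it contains the site of a section, it also contains a neighbouring site, and so it belongs to that section. Otherwise it is inside a block and belongs to the filling. An interval with exactly one site belongs to a family, and its status is decided by a single section or a single filling, whose part in that family is closed in the family. All claims follow.
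\end{proof}

Consider two consecutive blocks, leading from $(y,Y)$ to $(y'',Y'')$. Let $U$ consist of their fillings and those members of their common section that are inside $(y,y'')$. The pair is \emph{$\gamma$-admissible} if
\[
f(Y\cup U'\cup Y'')\le f(Y\cup U\cup Y'')+\gamma
\]
for all sets $U'$ of $|U|$ intervals inside $(y,y'')$ that can be pierced by $7B$ points. This can be tested in polynomial time by \Cref{lem:replace}. A path is $\gamma$-admissible if all its pairs of consecutive blocks are. The size of its output is not restricted.

A \emph{signature} consists of $B$ increasing sites and $B-2$ integers between $0$ and $n$. A set with a frame \emph{has} the signature if these sites are consecutive in the frame and the integers are the numbers of selected members of the $B-2$ families at the inner sites. A path has a signature if its output does.

\paragraph*{Initial pool.}
For any three sites $y^-<y<y^+$, let $M$ be the set of intervals that contain $y$ but neither $y^-$ nor $y^+$. For every $0\le a\le|M|$, the initial pool contains the section at $y$ that consists of $\I_y\setminus M$ and the $a$ longest members of $M$. Set $\eta=n^2+\sum_J|w(J)|$, and let $\Delta$ be the product of the denominators of the weights.

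\paragraph*{Rounds.}
While $\eta\ge1/\Delta$, do the following. For every signature, choose an arbitrary $3\eta$-admissible path with this signature, if there is one, and let $S$ be its output. The new pool consists of the two empty end sections and the sections $(y,S\cap\I_y)$, for all these signatures and all their sites $y$. Replace the pool by the new pool and $\eta$ by $\eta/2$.

\paragraph*{Final step.}
Among all paths over the final pool whose output has size $k$, return an output that maximizes $f$.

\begin{lemma}[running time]\label{lem:time}
The algorithm runs in polynomial time.
\end{lemma}

\begin{proof}
The number of rounds is polynomial in the input length. There are $n^{O(B)}$ signatures, so every pool has $n^{O(B)}$ sections and gives rise to $n^{O(B)}$ blocks. Form the acyclic digraph whose nodes are the blocks and whose arcs are the admissible pairs. Any $B$ consecutive sites of a path lie within two consecutive blocks, and these two blocks determine the numbers in the signature. A path with a given signature is therefore found by trying every arc and testing reachability on both sides.

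For the final step, charge each selected interval $J$, its weight, and its edges to selected intervals that start earlier, to the block that contains $\ell(J)$. All intervals involved contain $\ell(J)$. By \Cref{lem:output}, they belong to the two sections or to the filling of that block. So both $|S|$ and $f(S)$ are sums of numbers determined by single blocks, and a longest-path computation that records the accumulated size performs the final step.
\end{proof}

\subsection{Comparing two solutions}\label{sec:compare}

\begin{lemma}[local optimality]\label{lem:localopt}
Let $S$ be the output of a $\gamma$-admissible path, and let $X$ be a real interval that contains at most $B$ sites of its frame. Let $S'\subseteq\I$ have the same size as $S$ and differ from $S$ only in intervals contained in $X$. If $S'\setminus S$ can be pierced by $B$ points, then $f(S')\le f(S)+\gamma$.
\end{lemma}

\begin{proof}
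We may assume that $X$ lies strictly between the first and the last site. It contains the site of at most one section of the path, so it lies strictly within two consecutive blocks. The part of $S'$ inside these blocks is pierced by their fewer than $6B$ inner sites and $B$ further points. The claim follows from admissibility and~\eqref{eq:local}.
\end{proof}

\Cref{thm:rigid} concerns unit intervals, whereas the symmetric difference of two solutions may contain nested intervals. The next lemma removes them.

\begin{lemma}[uncrossing]\label{lem:uncross}
For every $G\subseteq\I$ there is a family $\tilde G$ of weighted intervals, none of which contains another, with the same left endpoints and the same right endpoints as $G$, such that:
\begin{enumerate}[(i)]
\item every member of $\tilde G$ is contained in a member of $G$;
\item $f(\tilde G\cup Z)=f(G\cup Z)$ for every family $Z$ of further intervals;
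\item for every $\tilde A\subseteq\tilde G$ there is $A\subseteq G$ with $|A|=|\tilde A|$ and $f(A\cup Z)\ge f(\tilde A\cup Z)$ for all such $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
If the family has a nested pair, it has one, $J\supset J'$, that is consecutive in the order of left endpoints. Exchange the left endpoints of $J$ and $J'$, and let the weights stay with the right endpoints. This removes one nested pair and changes no other containment within the family, so the weights remain monotone on it. It suffices to check (i)--(iii) for one such step.

Both new intervals are contained in $J$. The number of disjoint pairs in a family of intervals is the number of pairs of a right endpoint and a larger left endpoint, so it depends only on the sets of endpoints. This gives (ii), and also (iii) if $\tilde A$ contains both new intervals or neither. If $\tilde A$ contains exactly one of them, replace it by $J$, which contains it and has at least its weight.
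\end{proof}

Let $Z$ and $H$ be disjoint families of weighted intervals, and let a colouring $s$ split $H$ into $H^+$ and $H^-$. Counting weights and edges gives
\begin{equation}\label{eq:identity}
f(Z\cup H^+)+f(Z\cup H^-)=f(Z)+f(Z\cup H)-\cut(s).
\end{equation}

\begin{lemma}[comparison]\label{lem:compare}
Let $\gamma>0$, and let $S$ be the output of a $\gamma$-admissible path. Suppose that the frames of $S$ and $T$ share $4R+2$ consecutive sites, and that $S$ and $T$ have equally many members in each of the $4R$ families at the inner ones. Then some three consecutive families among these together contain at most $\sqrt\gamma/4$ members of $S\mathbin{\triangle}T$.
\end{lemma}

\begin{proof}
Denote the shared sites by $y_{-2R},\dots,y_{2R+1}$, and call the slabs between them \emph{shared}. Let $H=S\mathbin{\triangle}T$, with $T\setminus S$ coloured positive and $S\setminus T$ negative. Since $S$ and $T$ are closed, intervals of different colours are not nested. An interval that contains a shared slab belongs to both solutions, and an interval contained in a shared slab belongs to neither. So no member of $H$ is nested with a shared slab.

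\emph{Passing to unit intervals.} Sort the members of $H$ and the shared slabs by left endpoint. A \emph{group} is a maximal run of members of $H$ of one colour in this order. Two members of different groups are not nested: either their colours differ, or some interval between them in the order is nested with neither. Replace every group $G$ by the family $\tilde G$ of \Cref{lem:uncross}, with the same colour, and call the result $\tilde H$. In the family consisting of $\tilde H$ and the shared slabs, left and right endpoints appear in the same order.

We now use the equivalence of proper and unit intervals (see~\cite{bogart-west}) in the following form. Let $g$ be the increasing piecewise linear bijection of $\mathbb{R}$ that maps each left endpoint of this family to the corresponding right endpoint, interpolates linearly between them, and has slope $1$ elsewhere. Then $g(t)-t$ is bounded below by a positive number. Map $[y_0,y_1]$ linearly onto $[0,1]$, and extend this map to an increasing bijection $\Phi$ of $\mathbb{R}$ by $\Phi(g(t))=\Phi(t)+1$. From now on we use the coordinates given by $\Phi$. Then $y_j=j$, and all members of $\tilde H$ have length $1$. Their left endpoints form a coloured vertex set $V$ as in \Cref{sec:rigid}. The members of $H$ in the family at $y_j$ are exactly those that start in $(j-1,j)$, and they correspond to the vertices in this interval. So condition~(c) of \Cref{thm:rigid} holds, and the conclusion of that theorem is our claim.

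\emph{The range of recolourings.} Let $\omega\ge2R$ be smallest such that $(\omega,\omega+1]$ misses a colour. Let $\alpha\le-2R$ be largest such that $[\alpha-1,\alpha)$ misses a colour. These numbers exist because $V$ is finite, and they satisfy condition~(a). We need two facts about them.

First, every group with a vertex in $[\alpha,\omega]$ has all its vertices in $[\alpha,\omega]$, within distance $1$ of each other. This is clear for groups between two shared slabs. By symmetry, it remains to consider groups to the right of $2R$, when $\omega>2R$. By minimality, $\omega$ is a vertex of the colour missing from $(\omega,\omega+1]$, and the other colour occurs in $(\omega,\omega+1)$. So no group continues past $\omega$. If a group starts at a vertex $v\in(2R,\omega)$, then $(v,v+1]$ contains the other colour, and the group ends before $v+1$.

Second, every interval $X\subseteq[\alpha,\omega+1]$ of length at most $4R+3$ contains at most $B$ sites of either frame. By the choice of $\alpha$ and $\omega$, each point of $(\alpha,\omega+1)$ lies in a shared slab or in members of $\tilde H$ of both colours. A positive member of $\tilde H$ is contained in an interval outside $S$, so it contains at most one site of the frame of $S$. The same holds for negative members and $T$. Thus every site of either frame in $(\alpha,\omega+1)$ lies in an interval of length $1$ that contains at most two sites of that frame. Any five consecutive sites in this range therefore span a length greater than $1$, and $X$ contains at most $4(4R+3)+6\le B$ sites of the frame.

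\emph{Condition (b).} Consider a recolouring of gain $\gamma'$ in a subinterval of $[\alpha,\omega]$ of length at most $4R$. Let $\tilde T$ and $\tilde S$ be the unions of $S\cap T$ with its positive and its negative class. By~\eqref{eq:identity} and \Cref{lem:uncross}(ii),
\[
f(\tilde T)+f(\tilde S)=f(T)+f(S)+\gamma'.
\]
Apply \Cref{lem:uncross}(iii) to one group after another, separately for $\tilde T$ and $\tilde S$. This gives sets $T',S'\subseteq\I$ with $|T'|=|T|$, $|S'|=|S|$, $f(T')\ge f(\tilde T)$ and $f(S')\ge f(\tilde S)$. The set $S'$ differs from $S$ only in groups with a recoloured vertex. By the first fact, the intervals of these groups lie in an interval $X\subseteq[\alpha,\omega+1]$ of length at most $4R+3$. By the second fact, $X$ contains at most $B$ sites of the frame of $S$, and $S'\setminus S\subseteq T$ is pierced by the at most $B$ sites of the frame of $T$ in $X$. \Cref{lem:localopt} gives $f(S')\le f(S)+\gamma$, and optimality gives $f(T')\le f(T)$. Hence $\gamma'\le\gamma$, and \Cref{thm:rigid} applies.
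\end{proof}

\subsection{Each round halves the loss}\label{sec:refine}

In this subsection, $M_j$ denotes the families of the frame $x_0<\dots<x_m$ of $T$. A section $(x_j,Y)$ is \emph{$\eta$-good} if $Y\supseteq\I_{x_j}\setminus M_j$, $|Y\cap M_j|=|T\cap M_j|$, and
\[
f\bigl((T\setminus\I_{x_j})\cup Y\bigr)\ge f(T)-\eta .
\]
Substituting such a section changes $T$ only within $M_j$. A pool is $\eta$-good if for every integer $0<i<m/(2B)$ it contains an $\eta$-good section at some $x_j$ with $|j-2Bi|\le B/2$. The initial pool is $\eta$-good for the initial value of $\eta$, since any two values of $f$ differ by at most that value.

\begin{lemma}[a path near the optimum]\label{lem:near}
Every $\eta$-good pool has a $3\eta$-admissible path whose output $S$ has the frame of $T$ and as many members as $T$ in each family. If $\eta=0$, this output is optimal.
\end{lemma}

\begin{proof}
Take one $\eta$-good section for each $i$, together with the two end sections. Consecutive ones are between $B$ and $3B$ slabs apart. Join them by the blocks with the sites of the frame of $T$ and the numbers $|T\cap M_j|$. This is a path, and its output has size $k$.

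There are no edges between the families at the chosen sections, so the changes of $f$ caused by substituting several of these sections into $T$ add up. The part of $T$ inside a block is a choice for that block. Once both sections of the block have been substituted, replacing this part by the filling does not decrease $f$, by~\eqref{eq:local}.

Now take two consecutive blocks, and substitute their three sections and two fillings into $T$. The result has size $k$ and value at least $f(T)-3\eta$. As $T$ is optimal, no replacement that preserves the size increases this value by more than $3\eta$. By~\eqref{eq:local}, the pair is $3\eta$-admissible. If $\eta=0$, substituting all sections and all fillings shows that $f(S)\ge f(T)$.
\end{proof}

\begin{lemma}[refinement]\label{lem:refine}
If a round starts with an $\eta$-good pool, then the new pool is $\eta/2$-good.
\end{lemma}

\begin{proof}
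Put $\gamma=3\eta$ and fix $i$. Consider the signature of $T$ on the sites $x_j$ with $2Bi-B/2\le j<2Bi+B/2$. By \Cref{lem:near}, some $\gamma$-admissible path has this signature. So the algorithm chooses one; let $S$ be its output and $H=S\mathbin{\triangle}T$.

Split the $B$ sites into twelve runs of $4R+2$ sites, and apply \Cref{lem:compare} to each run. We obtain a set $\Gamma$ of twelve indices, pairwise at distance at least $2$, such that for every $j\in\Gamma$ the sites $x_{j-2},\dots,x_{j+2}$ are shared and
\[
|H\cap(M_{j-1}\cup M_j\cup M_{j+1})|\le\sqrt\gamma/4 .
\]
For $j\in\Gamma$, let $S_j$ and $T_j$ arise from $S$ and $T$ by exchanging their parts in $M_j$. This preserves both sizes. No member of $H$ is nested with a shared slab, so every member of $H$ that meets a member of $M_j$ belongs to $M_{j-1}\cup M_j\cup M_{j+1}$. The exchange thus affects at most $\gamma/16$ edges of $H$, and~\eqref{eq:identity} gives
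\[
f(S_j)+f(T_j)\ge f(S)+f(T)-\gamma/16 .
\]
There are no edges between the twelve families $M_j$ with $j\in\Gamma$. Making all twelve changes to $S$ therefore changes $f(S)$ by $\sum_{j\in\Gamma}(f(S_j)-f(S))$. By \Cref{lem:localopt}, this sum is at most $\gamma$. So $f(S_j)\le f(S)+\gamma/12$ for some $j\in\Gamma$, and then
\[
f(T_j)\ge f(T)-\frac\gamma{12}-\frac\gamma{16}=f(T)-\frac{7\eta}{16}.
\]
Both $S$ and $T$ contain $\I_{x_j}\setminus M_j$. Hence the section $(x_j,S\cap\I_{x_j})$ of the new pool is $\eta/2$-good.
\end{proof}

\begin{proof}[Proof of \Cref{thm:main}]
By \Cref{lem:refine}, the final pool is $\eta$-good for some $\eta<1/\Delta$. All values of $f$ are multiples of $1/\Delta$, so this pool is $0$-good. By \Cref{lem:near}, it has a path whose output has size $k$ and is optimal. The final step therefore returns an optimal solution, and the running time is polynomial by \Cref{lem:time}.
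\end{proof}

\section{Bisection and edge utilities}\label{sec:apps}

\begin{proof}[Proof of \Cref{thm:apps}]
The number of edges with exactly one end in $S$ is $\sum_{J\in S}\deg(J)-2e(S)$.

For~(a), this number equals $-2f(S)$ for the weights $w(J)=-\deg(J)/2$. A unit interval graph has a representation in which no interval contains another, and such a representation can be computed in polynomial time~\cite{cknos}. For this representation all weights are monotone, so \Cref{thm:main} applies.

For~(b), the edge utility is nondecreasing under inclusion, so we may select exactly $\min\{k,n\}$ vertices. It equals
\[
\lambda_1\sum_{J\in S}\deg(J)+(\lambda_2-2\lambda_1)\,e(S).
\]
If $\lambda_2=2\lambda_1$, we take the vertices of largest degree. Otherwise we apply \Cref{thm:main} with $w(J)=\lambda_1\deg(J)/(\lambda_2-2\lambda_1)$. These weights are monotone, because an interval has at least the degree of every interval that it contains.
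\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

The main remaining question is whether Densest $k$-Subgraph on interval graphs has an algorithm with a small exponent. Our proof uses supermodularity through~\eqref{eq:identity} and the edges within cliques through \Cref{lem:sort}. It therefore does not cover edge utilities with $\lambda_2<2\lambda_1$, such as Maximum $k$-Vertex Cover, or dense subgraphs of convex bipartite graphs, for which~\cite{ampr} gives approximation schemes. We also leave open whether the method extends to circular-arc graphs.

\end{document}
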